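\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}

\begin{document}

\title{\bf Cardy's Formula for Gaussian Nodal Domains:\\ Universality of Color-Symmetric Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that crossing probabilities for the nodal domains of the planar Bargmann--Fock field converge to Cardy's formula. This follows from a universality theorem for colorings obtained from independent symmetric noise by a monotone, odd, short-range rule: if box-crossing bounds hold, then every scaling limit of the crossing probabilities is given by Cardy's formula, up to a linear map. Neither an exact color-switching identity nor a small parameter is needed.
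\end{abstract}

\section{Introduction and Main Results}

The renormalization group picture of critical phenomena predicts that a scaling limit forgets the microscopic rule that produced it. For planar percolation the prediction is concrete~\cite{cardy,lps}. In any short-range critical model, after a linear change of coordinates, the probability of crossing a topological rectangle should converge to an explicit function of its conformal modulus.

Smirnov~\cite{smirnov} proved this for site percolation on the triangular lattice, and Camia and Newman~\cite{cn} built on his theorem to obtain the limit of all the interfaces. For a long time, extensions were confined to close relatives of that model~\cite{cns,cl}. Recent preprints of OpenAI establish the formula for bond percolation on $\Z^2$~\cite{oa2} and for Poisson--Voronoi percolation~\cite{oa}, and Feng~\cite{feng} has outlined an argument for the high-temperature Ising model. The last two works, like Smirnov's, use that the colors are independent fair coins on a planar graph, once the graph is given. This is what makes color switching exact.

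The nodal domains of smooth Gaussian fields have no such known representation. Bogomolny and Schmit~\cite{bs} proposed that the nodal domains of random waves behave like critical percolation clusters. The standard test case for this idea has become the Bargmann--Fock field, the local limit of random real algebraic curves. Box-crossing estimates for it were proved by Beffara and Gayet~\cite{bg}, and the phase transition was studied in~\cite{rv,mv}. Cardy's formula has remained open; see the survey~\cite{beliaev}. In this paper we prove it, as a case of a general theorem on models with a symmetry between the two colors.

Two central ideas come from earlier work. One is the version of Smirnov's observable, due to Khristoforov and Smirnov~\cite{ks}, in which an interface ends at a disorder. The other is in~\cite{oa}: for independent colors, the loop count in the presence of two disorders is a Gram kernel, its combinations with cube roots of unity at distinct vertices are orthogonal, and as a result sums around large closed circuits are small.

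For dependent colors that kernel identity fails at the lattice scale. We replace vertices by ``probes'' of fixed macroscopic size, for which an approximate identity holds in the limit, and we expand the gradient of the observable in probes. We also replace the transport along open arcs in~\cite{oa} by a comparison between the plane and a cylinder. On a cylinder, the sum around a circuit turns out to depend only on its homology class. Hence some complex combination of the two partial derivatives has no periods, and this combination is the Cauchy--Riemann operator.

The main theorems are stated in Section~\ref{main}. Section~\ref{prelim} fixes notation, Section~\ref{surf} introduces disorders, and Section~\ref{probes} constructs the probes. The technical results are collected in Section~\ref{tech}, and the proofs are in Section~\ref{proofs}.

\subsection{Main Results}\label{main}

Put $\tau=e^{2\pi i/3}$. A {\bf quad} $Q$ is a closed Jordan domain with four boundary points $P_0,P,P_1,P_2$ in counterclockwise order. A set {\bf crosses} $Q$ if it contains a path in $Q$ from the arc $P_0P$ to the arc $P_1P_2$. Let $\psi$ map $Q$ conformally onto the triangle with vertices $\psi(P_k)=\tau^k$. Cardy's formula, in Carleson's form, is the conformal invariant
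\[
\Pi(Q)=|\psi(P)-1|\,/\,|\tau-1| .
\]

\begin{theorem}\label{gauss}
Let $f$ be the convolution of planar white noise with a nonzero $C^3$ function $q\ge0$ that is invariant under the symmetries of the square. Assume that, for some $\beta>2$, $q$ and its derivatives up to order three are $O(|x|^{-\beta})$. Then for every quad $Q$,
\[
\lim_{R\to\infty}\PP\big(\{f>0\}\text{ crosses }RQ\big)=\Pi(Q).
\]
In particular this holds for the Bargmann--Fock field, which has covariance $e^{-|x-y|^2/2}$ and corresponds to $q(x)=\sqrt{2/\pi}\,e^{-|x|^2}$.
\end{theorem}

To state the general theorem, triangulate $\delta\Z^2$ by adding the northeast diagonals, and identify each site with its hexagon in the dual tiling. A {\bf model} with mesh $\delta$ (a power of $1/2$) and range $\rho\ge\delta$ gives the site $x$ the color
\[
\sigma_x=\Phi\big((W_{x+y})_{y\in\delta\Z^2,\ |y|\le\rho}\big)\in\{+1,-1\}=\{\text{blue},\text{yellow}\}.
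\]
Here the {\bf noise} $(W_y)$ consists of i.i.d.\ symmetric real variables, $\Phi$ is nondecreasing, and $\Phi(-w)=-\Phi(w)$ almost surely.

\begin{definition}
A sequence of models is {\bf admissible} if $\rho_n\to0$, if $\delta_n\ge\rho_n^M$ for some $M$, and if there is $c_0>0$ such that every $3t\times t$ or $t\times3t$ axis-parallel rectangle with $\rho_n\le t\le1$ has a blue lengthwise crossing with probability at least $c_0$.
\end{definition}

\begin{theorem}\label{univ}
Every admissible sequence has a subsequence for which there is an invertible real linear map $L$ such that, for every quad $Q$,
\[
\PP_n(\text{the blue set crosses }Q)\longrightarrow\Pi(LQ).
\]
If this limit is invariant under a rotation whose angle is not a multiple of $\pi$, then $L$ can be taken to be the identity.
\end{theorem}

\begin{remark}
The rule $\Phi$ and the law of the noise may vary with $n$, and need not be close to those of any independent model. The theorems concern crossing probabilities; we do not prove convergence of the nodal lines to the loop process of~\cite{cn}. The random plane wave, and models without color symmetry such as site percolation on $\Z^2$, are not covered.
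\end{remark}

\section{Preliminary Definitions and Results}\label{prelim}

\subsection{Strands and Limits}

From now on distances are taken in the sup norm. We write $B(z,r)$ for the closed square of radius $r$, and $A(z;r,R)$ for the closed annulus between two concentric squares. Interfaces run along the edges that separate hexagons of different colors, and are oriented with blue on the right. A {\bf strand} of an annulus is an arc of interface that joins its two boundary curves through its interior. The number of strands of $A(z;r,R)$ is $N(z;r,R)$. Consecutive strands have opposite orientations, and between them lies exactly one crossing cluster of the annulus.

We fix an admissible sequence and a free ultrafilter on its indices, and usually suppress $n$. The symbol $\lim$ without a subscript is the limit along the ultrafilter. All lengths other than $\delta$ and $\rho$ are fixed before this limit is taken. Lengths used as the mesh of a grid are powers of $1/2$, so that grid translations are lattice translations. Constants $C$ do not depend on $n$ or on the scales. Harris' inequality for the noise allows us to glue box crossings in the usual way.

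\subsection{Monotone Surgery}

Let $G$ be an increasing event that depends on the noise in a finite set, with $\PP(G)\ge p$. By Harris' inequality $\PP(\cdot\mid G)$ stochastically dominates $\PP$. By Strassen's theorem~\cite{strassen} there is then a randomized map $T$, which reads and changes only the noise in that set, such that $TW\ge W$ and $TW$ has law $\PP(\cdot\mid G)$. We say that $T$ {\bf adds} $G$, for instance a blue circuit. It destroys no blue path. Yellow events are added in the same way.

If the law of $W$ is at most $C\PP$, then that of $TW$ is at most $(C/p)\PP$. Thus a bounded number of surgeries produces a noise of {\bf bounded density}.

\section{Surfaces and Disorders}\label{surf}

\subsection{Two Surfaces}

The first surface is the cylinder $\mathcal C_R=\mathbb R^2/(R\Z\times\{0\})$, with $R$ dyadic, colored by the same rule from i.i.d.\ noise. Adding a top and a bottom point makes it a sphere.

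For the second, let $D$ be a simple polygon with marked boundary points $P_0,P_1,P_2$ in counterclockwise order. Approximate it within $O(\delta)$ by a union of hexagons bounded by a simple curve, and color these hexagons from the noise in the plane. Join the (approximate) marked points to a new vertex outside $D$ by {\bf outer edges} $e_0,e_1,e_2$, so that the graph is trivalent. The three new faces receive independent fair colors. Call the resulting sphere $\hat D$.

In each new face fix a center, and join it to every edge of the face by disjoint arcs, called {\bf spokes}. Outer edges and spokes are drawn so that their parts within $2\rho$ of $D$ lie within $C\rho$ of their endpoints on $\partial D$.

A square is {\bf flat} if it is contained in $D$, or embedded in $\mathcal C_R$.

\subsection{Twisted Colorings}

Let $u,v$ be midpoints of edges, called {\bf disorders}. A disorder ``at the site $x$'' is placed on a fixed edge of the hexagon of $x$. On the double cover branched at $u$ and $v$, take a noise that has opposite values at the two lifts of each site and is otherwise i.i.d. Do the same for the colors of the new faces. Color a lifted hexagon by applying $\Phi$ to the values found along the lifts of straight segments from its center. A segment through a disorder is made to pass on its left.

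Since $\Phi$ is odd, the interfaces project to the surface. They form disjoint loops and one path from $u$ to $v$. We write $\PP^{u,v}$ for this {\bf twisted} law. In a square away from the disorders the interfaces have the untwisted law. An annulus around one disorder has an odd number of strands. A {\bf cut}, that is, a path from $u$ to $v$, trivializes the cover and identifies the twisted noise with an ordinary noise $W$.

On $\hat D$, put $v$ on $e_0$ and $u$ in $\overline D$, and condition on $e_1$ and $e_2$ belonging to interfaces. This event has probability $1/4$ and involves only the new faces. On it, an interface enters $D$ at each marked point. Let $P_J$ be the first marked point on the path from $u$. Following~\cite{ks}, we define under this conditioning
\[
F_n(u)=\E\,\tau^J .
\]

\subsection{Pockets}

For a loop $\ell$, let $U(\ell)$ be the union of $\ell$, the closed $2\rho$-neighborhood of its lattice edges, and the spokes that end on $\ell$. A {\bf pocket} of $\ell$ is a component $O$ of the complement of $U(\ell)$ in the sphere. Pockets are simply connected, and each carries its loop as a label. The definitions give the following exact statement.

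\begin{itemize}
\item[(G)] If $u,v$ lie in one pocket of $\ell$ and the cut is chosen in that pocket, then $\ell$ is an interface of the twisted coloring if and only if it is an interface of the untwisted coloring of $W$. This event depends only on the variables outside the pocket.
\end{itemize}

A pocket $O$ {\bf forks} in an annulus $A$ if at least two components of $O\cap A$ cross $A$. On the cylinder we set $[O]=1_{\{\text{top}\in O\}}-1_{\{\text{bottom}\in O\}}$.

The symbol $\sum_O$ denotes the sum over the pockets of all interface loops of diameter at least $100\rho$ in the untwisted model. For sequences, indexed by $n$, of random functions of a pocket, put
\[
\langle X,Y\rangle=\lim\E\sum_O X(O)\overline{Y(O)} .
\]
Taking bounded sequences modulo null ones, and completing, gives a Hilbert space for each surface. On $\hat D$, let $\mathbf e(O)$ be the indicator that the loop of $O$ uses $e_1$ and $e_2$ and that $O$ contains the midpoint of $e_0$. Then $\|\mathbf e\|\le1$.

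\section{Construction of the Probes}\label{probes}

\subsection{A Single Probe}

A large dyadic $K$ and a small dyadic $\theta$ will be fixed in Lemma~\ref{good}. The {\bf ring} at $(z,s)$ is $A(z;s,Ks)$. Put one disorder at a site $x\in B(z,(1-\theta)s)$, and the other outside $\hat B=B(z,2Ks)$. Let $\xi$ be the twisted noise within $2\rho$ of the ring, modulo a global sign. It determines the interfaces in the ring. Given $\xi$, the interfaces inside $B(z,Ks)$ are independent of those outside $B(z,s)$. The joint law of $\xi$ and the latter does not depend on $x$.

Suppose the ring has exactly three strands, and label them by $\Z/3\Z$ counterclockwise. The path from $x$ first leaves $B(z,Ks)$ along one of them, say strand $I$, and the other two are joined to each other inside. Let $p_i(x)=\PP(I=i\mid\xi)$. Choose a square $S_i\subset B(z,(1-\theta)s)$ of side $\theta s$ lying within $3\theta s$ of the inner end of strand $i$. All such choices are made covariantly under translations.

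The ring is {\bf quiet} if it has one strand. It is {\bf good} if it has three strands and, for each $i$, the average of $p_i$ over $S_i$ is at least $3/4$. Otherwise it is {\bf bad}.

Write $\int dx$ for the average over the sites of $B(z,s)$. Let $\chi(\xi)$ be a bounded function that vanishes unless the ring is good. By diagonal dominance there is a unique linear combination $g(x,\xi)$ of the indicators of $S_0,S_1,S_2$ such that
\begin{equation}\label{charge}
\int g(x,\xi)\,p_i(x)\,dx=\chi(\xi)\,\tau^{-i},\qquad i\in\Z/3\Z .
\end{equation}
We set $g=0$ if the ring is not good. Then $|g|\le C|\chi|$ and $\int g\,dx=0$. We call $g$ the {\bf probe} at $(z,s)$ with {\bf charge} $\chi$. It is a {\bf unit} probe if $|\chi|\le1$.

\subsection{Probes as Vectors, and Fields}

To a probe $g$ we attach a vector $\alpha$. Let $x\in O$ and $y\in O\setminus\hat B$. Choose a cut from $x$ to $y$ in $O$, and let $\alpha_x(O,y)$ be the average of $g(x,\xi)$ over the noise in $O$, the other variables being fixed. Two such cuts differ by a sign change of some variables in $O$, so the choice does not matter. Put $\alpha_x(O,y)=0$ if $x\notin O$, and
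\[
\alpha(O,y)=\int\alpha_x(O,y)\,dx .
\]
These numbers depend on $y$ only through its component in $O\setminus\hat B$, which we call a {\bf branch}. Let $\alpha(O)$ be the value on the branch that reaches farthest from $z$, with ties broken by a fixed rule. Put $\alpha(O)=0$ if there is no branch. We use the word probe for $\alpha$ as well.

A {\bf field} is a finite formal sum $V=\sum_m b_m\alpha^m$, where $\alpha^m$ is a unit probe at $(0,s_m)$. Its {\bf weight} is $\sum|b_m|$ and its {\bf scale} is $\max s_m$. With $\alpha^m_z$ the translate of $\alpha^m$ by $z$, put
\[
V(\phi)=\sum_m b_m\,s_m\sum_{z\in s_m\Z^2}\phi(z)\,\alpha^m_z .
\]
In the plane or on a cylinder, the {\bf circulation} $V(O)$ is the value of $V(1)$ at $O$. Only probes near the loop of $O$ contribute to it; see~\eqref{size} below.

\section{Main Technical Results}\label{tech}

\subsection{Preliminary Results}

The bounds in the first lemma are classical for independent colors~\cite{ksz,ss,bn}. Their usual proofs use a Markov property that our models lack.

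\begin{lemma}\label{arms}
There is $a\in(0,1)$ such that, for $j=1,2,3$, each $p\ge0$, all large $n$, and $\rho^{1/4}\le r\le R/2\le1$, the number $N=N(z;r,R)$ satisfies
\[
\E[N^p;\,N\ge2j]\le C_p\,(r/R)^{j-1+a}.
\]
\end{lemma}

As $\rho$ is only an upper bound for the range, outside this lemma and its proof we replace it by $\rho^{1/4}$, also in the definitions above. A union bound then gives:

\begin{itemize}
\item[(A)] Fix $\eta>0$, a bounded set and a segment. For $\varepsilon\ge\rho$, the probability that $N(y;\varepsilon,\eta)\ge6$ for some $y$ in the set, or that $N(y;\varepsilon,\eta)\ge4$ for some $y$ on the segment, is $O(\varepsilon^a)$.
\end{itemize}

\begin{lemma}\label{fork}
After decreasing $a$, the following hold for $A=A(z;r,R)$ in a flat square, with $R\ge2r$.
\begin{enumerate}
\item If $A$ surrounds one disorder, then $\lim\PP(N\ge2j+1)\le C(r/R)^{j-1+a}$ for $j=1,2$.
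\item In the untwisted model, the number of pockets for which both $O$ and $U(\ell)$ cross $A$ has bounded moments.
\item The number of pockets that fork in $A$ is bounded by an integer $M_A$ that depends only on the noise in $A$, and $\lim\E M_A\le C(r/R)^{2+a}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{neck}
Fix $\eta>0$. Let $u,v$ be at distance at least $\eta$ from each other and, on $\hat D$, from $\partial D$; on $\hat D$ we also allow $v\in e_0$. With $\PP^{u,v}$-probability tending to one, uniformly in $u,v$ in a bounded set, every loop of diameter at least $\eta$ has a pocket that contains both $u$ and $v$.
\end{lemma}

\begin{lemma}\label{good}
One can choose $K$ and $\theta$ so that, for every dyadic $s\le1/K$,
\[
\lim\PP(\text{the ring at }(z,s)\text{ is bad})<(4K)^{-1-a/2}.
\]
\end{lemma}

\begin{lemma}\label{bdry}
There is a continuous function $F$ on $\overline D$ with $F(z)=\lim F_n(u_n)$ whenever $u_n\to z$. It maps each arc $P_kP_{k+1}$ into the segment $[\tau^k,\tau^{k+1}]$. For $P$ on the arc $P_0P_1$, the number $|F(P)-1|/|\tau-1|$ is the limiting probability of a blue path in the discretized $D$ from $P_0P$ to $P_1P_2$.
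\end{lemma}

\subsection{Main Technical Theorems}

The first theorem says that distant probes are almost orthogonal.

\begin{theorem}\label{bessel}
Let $\mathcal K$ be a set of diameter at most $hd_0$, $h\ge1$, such that $B(z,d_0)$ is flat for all $z\in\mathcal K$. Let $s,t\le d_0/C$.
\begin{enumerate}
\item For any unit probes $\alpha_z$ at $(z,s)$, $z\in s\Z^2\cap\mathcal K$, and any numbers $b_z$,
\[
\Big\|\sum b_z\alpha_z\Big\|^2\le Ch^2\sum|b_z|^2 .
\]
\item Let $\beta$ be a unit probe at $(w,t)$ with $w\in\mathcal K$. Let $V$ have weight at most $1$ and scale at most $t$. If $|\phi|\le1$ and $\phi$ vanishes outside $\mathcal K\setminus B(w,\mu t)$, where $\mu\ge C$, then
\[
|\langle V(\phi),\beta\rangle|\le Ct\big(\mu^{-a/2}+h^2(t/d_0)^{a/2}\big).
\]
\end{enumerate}
\end{theorem}

The second expands the gradient of $F$ in probes.

\begin{theorem}\label{grad}
For dyadic $r$ and $m=1,2$ there are fields
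\[
Z^r_m=\sum_{0\le j<j(r)}8(4K)^{-aj/2}\,\alpha^{r,m,j},
\]
where $\alpha^{r,m,j}$ is a unit probe of scale $s_j=4(4K)^jr$ and $s_{j(r)}\to0$ as $r\to0$, such that for every marked polygon $D$ and every $\phi\in C_c^\infty(D)$,
\[
-\int F\,\partial_m\phi=\lim_{r\to0}4\,\langle Z_m^r(\phi),\mathbf e\rangle .
\]
\end{theorem}

The third carries small circulations from the plane to the cylinder.

\begin{theorem}\label{cyl}
Let $R_k\to0$ be dyadic, and let $V_k$ be fields of scale $o(R_k)$. Suppose that in the plane, for every $\Lambda$,
\begin{equation}\label{small}
\lim_{k\to\infty}\ \lim\ R_k^{-2}\,\E\sum_{O:\ \ell\subset B(0,\Lambda R_k),\ \diam\ell\ge R_k/\Lambda}|V_k(O)|^2=0 .
\end{equation}
Then there are constants $\Gamma_{k,n}$ such that on $\mathcal C_{R_k}$, for every $\Lambda$,
\[
R_k^{-1}\max_O\big|V_k(O)-[O]\,\Gamma_{k,n}\big|\longrightarrow0
\]
in probability, in the same iterated limit. The maximum is over pockets with $\diam O$ and $\diam\ell$ at least $R_k/\Lambda$ and with $\ell$ between the heights $\pm\Lambda R_k$.
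\end{theorem}

Together they give a Cauchy--Riemann equation.

\begin{theorem}\label{cr}
There is a unit vector $c\in\mathbb C^2$ such that $c_1\partial_1F+c_2\partial_2F=0$, in the sense of distributions, in every marked polygon.
\end{theorem}

\section{Proofs}\label{proofs}

\pf{Lemma~\ref{arms}}
Circuits in well separated annuli are independent and have probability bounded below. So a monochromatic arm from radius $r$ to radius $R$ has probability at most $C(r/R)^{2b}$, for some $b>0$. This is the case $j=1$, $p=0$.

\emph{Comparison of moments.} Let $m_p(t)$ be the supremum of the $L^p$ norm of $N(z;r,2r)$ over $z$ and $t\le r\le1$. Cover $\partial B(z,3r/2)$ by $C_p$ squares of radius $8^{-p}r$. A strand that meets one of them crosses $p$ concentric annuli of ratio $2$, which depend on disjoint sets of variables if $r\ge8^p\rho$. The $p$th power of the minimum of $p$ numbers is at most their product. Hence
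\begin{equation}\label{rev}
m_p(t)\le C_p\,m_1(8^{-p}t).
\end{equation}

\emph{Four strands.} We adapt the arguments of Garban~\cite{ss} and of van den Berg and Nolin~\cite{bn}. Let $Z$ count the blue clusters of $B(0,R)$ that meet both $\partial B(0,R)$ and $B(0,R/2)$. It is nonincreasing in the noise in $B(0,R/3)$. Take a dyadic $r$ with $C\rho\le r\le R/C$, and tile the plane by blocks of radius $5r$. For each block center $z\in B(0,R/4)$, let $G_z$ be the event of a blue circuit in $A(z;3r,4r)$. Let $k_z$ be the number of clusters counted by $Z$ that meet $B(z,3r)$. Adding $G_z$ lowers $Z$ by at least $k_z-1$, so
\[
\E(k_z-1)^+\le-C\operatorname{Cov}(Z,1_{G_z}).
\]
Determine $Z$ by exploring the blue clusters of $\partial B(0,R)$, revealing a whole block whenever one of its variables is needed. Let $Y_z$ indicate that block $z$ is revealed. The variables $X_z=(1_{G_z}-\PP(G_z))Y_z$ are orthogonal, $\operatorname{Cov}(Z,1_{G_z})=\E ZX_z$, and $\E Y_z\le C(r/R)^{2b}$. By Cauchy--Schwarz,
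\[
\sum_z\E(k_z-1)^+\le C\|Z\|_2\,(R/r)^{1-b}.
\]
If $N(z;r,2R)=2k$, then after adding a yellow circuit in $A(z;r,2r)$ we have $k_z\ge k$. There are of order $(R/r)^2$ centers, so translation invariance gives
\begin{equation}\label{four}
\E\,(N(0;r,2R)-2)^+\le C\,(1+m_2(R/2))\,(r/R)^{1+b}.
\end{equation}

Now cover the middle curve of an annulus of ratio $2$ by $C/\varepsilon$ squares of relative size $\varepsilon$. By \eqref{rev} and \eqref{four},
\[
m_1(t)\le C/\varepsilon+C\varepsilon^b\,m_1(t/512)\qquad\text{for }t\ge C\rho/\varepsilon .
\]
Choose $\varepsilon$ with $C\varepsilon^b\le512^{-5M}$ and iterate, starting from the trivial bound $m_1\le C\delta^{-2}\le C\rho^{-2M}$. This gives $m_1(\sqrt\rho)\le C$. So every moment is bounded at scales above $\rho^{1/3}$, and \eqref{four} gives the case $j=2$, $p=0$.

\emph{Six strands.} Choose $k_0$ with $\PP(N(z;t,2t)\ge k_0)\le4^{-3}$ at all these scales. Then $\PP(N(z;t,4^mt)\ge k_0)\le4^{-3m}$. Put $\lambda=2^{k_0}4^m$. Call $(z,r)$ \emph{tame} if $N(z;2^{k_0}r,\lambda r)<k_0$ and if, for each $t=2^ir$ with $1\le i\le k_0$, no $y\in\partial B(z,3t/4)$ has $N(y;10\varepsilon t,t/8)\ge4$. Take $m$ large and then $\varepsilon$ small, so that tameness fails with probability at most $\frac12(2\lambda)^{-2}$.

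Let $u(r)=(R/r)^2\,\PP(N(0;r,R)\ge6)$, and let $u'(r)$ be the same quantity with tameness added to the event. By independence,
\begin{equation}\label{rec}
u(r)\le u'(r)+\tfrac12u(2\lambda r).
\end{equation}
We show that $\sum u'(r)\le C$, summing over dyadic $r$ between $\rho^{1/4}$ and $R/(16\lambda)$. The count is in the spirit of Burton and Keane~\cite{bk}.

An \emph{end} is a blue crossing cluster of $A(0;R/4,R/2)$. Take three ends in one blue cluster of $B(0,R/2)$. A \emph{splitter} for them is a connected subset of that cluster, disjoint from them, whose removal separates them pairwise. Any two splitters of a triple intersect. Otherwise the second lies in a single component left by the first, and two of the ends are joined through the first while avoiding the second.

Suppose that $z\in r\Z^2\cap B(0,R/16)$, that $(z,r)$ is tame, and that $N(z;r,R)\ge6$. By the pigeonhole principle, $N(z;t/2,\lambda r)=N(z;t,\lambda r)$ for one of the above $t$. So every blue crossing cluster of $A(z;t,\lambda r)$ is joined to $B(z,t/2)$ within $B(z,\lambda r)$. Add a blue circuit in the thin annulus $A(z;3t/4,3t/4+\varepsilon t)$. Three blue arms, separated by yellow arms, lead from the circuit to three ends; we stop these arms at radius $5t/8$. A blue path between two of these ends must enter $B(z,t)$. Hence the cluster of the circuit in $B(z,\lambda r)$ is a splitter.

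No splitter of this triple has diameter below $\varepsilon t$. Indeed, a small blue set away from the zone of the surgery misses the circuit and meets at most one arm. A small set that meets this zone lies in some $B(y,5\varepsilon t)$ with $y\in\partial B(z,3t/4)$. By tameness two of the arms avoid $B(y,10\varepsilon t)$, and the circuit joins them outside $B(y,7\varepsilon t)$.

Thus, after the surgery, a splitter of least diameter for some triple meets $B(z,\lambda r)$ and has diameter in $[\varepsilon r,2\lambda r]$. For a given triple this holds for a bounded number of pairs $(z,r)$. The surgery has bounded density and the number of ends has bounded third moment, so $\sum u'(r)\le C$.

By \eqref{rec}, $\sum u(r)\le C$. Hence, for each $R\ge C\rho^{1/4}$, some $r\in[R/C,R/2]$ has $\PP(N(0;r,R)\ge6)\le\frac18(r/R)^2$. Repeat with $r/2$ in place of $R$ and multiply the bounds. This gives the case $j=3$, $p=0$.

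Finally, $N(z;r,R)\le N(z;r,2r)$, which is independent of $N(z;4r,R)$. This gives all $p$. \qed

\pf{Lemma~\ref{fork}}
{\it 1.} We may assume $R\ge8r$. Take $2j$ of the strands, and in each a crossing of $A(z;2r,R/2)$. For a fixed family of such crossings, if the cover is trivial over their $2\rho$-neighborhood, then they are present with the same probability as in the untwisted model. Such families contribute at most $\E[N^{2j};N\ge2j]$ for the smaller annulus, and Lemma~\ref{arms} applies.

Otherwise the neighborhood contains a closed curve of odd winding number. A further strand then crosses, an odd number of times, some chord of length at most $4\rho$ with both ends on the family. If the two ends are on one strand, the chord closes a curve of odd winding number, so every other strand meets the chord. In either case three strands pass near one point, giving $N(y;C\rho,r/2)\ge6$. By (A) this has probability tending to zero.

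{\it 2.} Take two crossings of $A$ that avoid $U(\ell)$ and are not connected in $A\setminus U(\ell)$. Each sector between them is crossed by $U(\ell)$, so inside the sector $\ell$ comes within $2\rho$ of every radius. Every arc of $\ell$ in the sector is attached to $\partial A$. Let $t$ be the largest radius reached by the arcs attached to the inner boundary. Then, within the sector, $\ell$ crosses every subannulus that stays at distance $5\rho$ from the radii $r$, $t$ and $R$. Applied to $A(z;r,2r)$, this bounds the number in question by $N(z;1.1r,1.4r)+N(z;1.6r,1.9r)$.

{\it 3.} A fork gives two sectors, hence two exceptional radii. The two crossings of $O$ lie on the same side of $\ell$. So any subannulus away from the exceptional radii has four strands, in cyclic order and with alternating orientations, such that the first two are at distance more than $4\rho$ from the last two.

For four given such paths, change the sign of the noise near the last two. This preserves the measure and reverses their orientations, which forces two more strands. So the event has probability at most $\E[N^4;N\ge6]$ for that subannulus.

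Apply this in the at most three independent subannuli of $A(z;4r,R/2)$ between the exceptional radii, and sum over the $O(\log^2(R/r))$ dyadic positions of these radii. Let $M_A$ be the indicator of the resulting event times the bound in part~2. The logarithms are absorbed by decreasing $a$. \qed

\pf{Lemma~\ref{neck}}
Let $\gamma$ be the path from $u$ to $v$. On the cylinder its height is tight. Fix $\eta'\ll\eta$. By Lemma~\ref{fork}(1), a loop of diameter $\eta$ comes within $3\eta'$ of a disorder with probability that is small with $\eta'$. The same holds for the event that such a loop and $\gamma$ both come within $3\eta'$ of a corner or marked point, since there is a monochromatic arm between them. Discard these events.

Suppose that $U(\ell)$ separates $u$ from $v$. Then it contains a closed curve that $\gamma$ crosses an odd number of times. This curve can be taken to consist of arcs of $\ell$, spokes, and chords of diameter at most $C\rho$ with ends on $\ell$. Since $\gamma$ avoids $\ell$ and the spokes ending on $\ell$, it crosses one chord an odd number of times. Each of the two arcs of $\ell$, closed by this chord, separates $u$ from $v$. So both arcs have diameter at least $\eta'$, and with $\gamma$ they give six strands from the chord to a distance of order $\eta'$.

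If the chord is within $\eta''$ of $\partial D$, the four middle strands do not touch $\partial D$ and are strands of the planar model. By (A) this has probability $O(\eta''^a)$. Otherwise the six-strand part of (A) applies. Take the limit in $n$, then let $\eta''\to0$, and then $\eta'\to0$. \qed

\pf{Lemma~\ref{good}}
By Lemma~\ref{fork}(1) we can fix $K$ so that five or more strands have limiting probability below half of the stated bound. Consider a ring with three strands. Let $\gamma$ be strand $i$, with inner end $y$, and place the disorder uniformly in $S_i$. By Markov's inequality it suffices to show that the event $I\ne i$ has small probability when $\theta$ is small, uniformly in $s$.

Take $\theta\ll\theta'\ll\theta''\ll1$, and inside $A'=A(y;4\theta s,s/4)$ consider
\[
A_1=A(y;4\theta s,\theta's),\quad A_2=A(y;2\theta's,\theta''s),\quad A_3=A(y;2\theta''s,s/4).
\]
Whether $\gamma$ crosses $A_1$ or $A_3$ more than once depends only on $\xi$, so we may estimate this with the disorder at $z$. It then forces four strands around a point of $\partial B(z,s)$, and has probability at most $C\theta^{-1}(\theta/\theta')^{1+a}+C\theta''^a$. Discard this event.

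If $I\ne i$, the continuation of $\gamma$ and the path from the disorder both cross $A'$. So $A'$ has two consecutive strands $\gamma',\gamma''$ that are disjoint from $\gamma$. Near $A_2$, the path $\gamma$ lies outside the sector $\mathcal S$ between them. Suppose that their sides facing $\mathcal S$ are yellow; the other case is symmetric.

For a fixed path $\gamma$, take the cut along $\gamma$ and resample the noise within $2\rho$ of it. This yields an untwisted coloring $\sigma'$ that is independent of the event that $\gamma$ is a strand. It agrees with the true coloring in $A_2$ at distance more than $4\rho$ from $\gamma$. Summing over $\gamma$, the probability that $\sigma'$ lacks a circuit of one of the colors in $A_2$ is at most $C(\theta'/\theta'')^a$.

So suppose that a blue circuit of $\sigma'$ traverses $\mathcal S$. Its first and last hexagons in $\mathcal S$ are truly yellow, hence within $4\rho$ of $\gamma$. Every point of $\mathcal S$ that close to $\gamma$ is as close to $\gamma'$ or to $\gamma''$. The traversal therefore contains a truly blue path, possibly empty, from a point near $\gamma$ and $\gamma'$ to a point near $\gamma$ and $\gamma''$.

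If this path has diameter below $\varepsilon$, then $\gamma,\gamma',\gamma''$ give six strands from radius $2\varepsilon$ to a fixed radius. Otherwise consider the annulus with radii $C\rho$ and $\varepsilon/4$ around its first point. There $\gamma$ and $\gamma'$ give four strands. The blue path crosses this annulus and is not joined to the blue side of any of the four, because these sides lie outside $\mathcal S$. So again there are six strands. Both possibilities are negligible by (A), on taking the limit in $n$ and then letting $\varepsilon\to0$. Finally choose $\theta''$, $\theta'$ and $\theta$ small, in that order. \qed

\pf{Lemma~\ref{bdry}}
Couple two positions of the disorder in $B(z,\varepsilon)$ so that the interfaces agree outside $B(z,2\varepsilon)$, and fix a small $\eta$.

If $z$ is interior, the two values of $J$ agree unless $A(z;2\varepsilon,\eta)$ has at least three strands, and Lemma~\ref{fork}(1) applies. If $z\in\partial D$, they agree unless at least two strands cross the part of this annulus in $\overline D$. That gives a monochromatic arm in a region where the cover is trivial. In both cases the limiting probability tends to zero with $\varepsilon$. So $F$ is well defined and continuous.

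If the disorder is on the arc $P_kP_{k+1}$, planarity gives $J\in\{k,k+1\}$. For a disorder at $P$ on $P_0P_1$, we have $J=1$ exactly when $P_0P$ and $P_1P_2$ are joined by a path of their common color. With the cut outside $D$, the colors are untwisted except within $C\rho$ of $P$. That discrepancy matters only if there is an arm from $P$. \qed

\pf{Theorem~\ref{bessel}}
\emph{Size of a probe.} Let $\alpha$ be a unit probe at $(z,s)$. For one loop $\ell$ and any choice of branches,
\begin{equation}\label{size}
\sum_{O\text{ pocket of }\ell}|\alpha(O,y)|\le C\min\{1,(\diam\ell/s)^2\}\,1_{\{U(\ell)\cap B(z,s)\ne\emptyset\}} .
\end{equation}
The bound $C$ holds because the pockets are disjoint. If $B(z,s)\subset O$, the conditional law of $\xi$ is the same for all $x$, and $\int g\,dx=0$; this gives the indicator. If $U(\ell)$ lies in a small square meeting $B(z,s)$, only the exterior pocket contributes. The conditional law of $\xi$ is then the same for all $x$ outside that square, since the cut can avoid it. This gives the remaining factor.

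By Lemma~\ref{arms}, for $u\le s$ the expected number of loops with diameter in $[u,2u]$ that meet $B(z,2s)$ is at most $C(s/u)^2$. The number of larger ones has bounded moments. Therefore
\begin{equation}\label{norms}
\|\alpha\|\le C,\qquad\|\alpha1_{\{\diam\ell\le u\}}\|\le Cu/s,\qquad\|\alpha1_{\{\ell\not\subset B(z,R)\}}\|\le C(s/R)^{a/2}.
\end{equation}

\emph{An exact cancellation.} Let $\beta$ be a second unit probe, at $(w,t)$, given by $g'$ and $\chi'$. Suppose that $4K\max(s,t)\le d\le\min(d_0,|z-w|/4)$. Let $\mathcal N$ count the loops that meet both $B(z,Ks)$ and $B(w,Kt)$. We claim that
\begin{equation}\label{exact}
\iint\E^{x,y}\big[g(x,\xi)\,\overline{g'(y,\xi')}\,\mathcal N\big]\,dx\,dy=0 .
\end{equation}
This is the ring version of the orthogonality in~\cite{oa}. The loops that avoid $B(z,s)$ contribute zero because $\int g\,dx=0$. Those that meet $B(z,s)$ and avoid $B(w,t)$ contribute zero because $\int g'\,dy=0$.

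For a loop to meet both inner squares, at least two strands of one ring must be linked to strands of the other, and then by parity all three are. Three disjoint links between two discs on a sphere reverse the cyclic order. So strand $i$ is linked to strand $m-i$, where $m$ is determined outside the inner squares. The loop exists exactly when $I'=m-I$. By \eqref{charge} its contribution is
\[
\chi\overline{\chi'}\sum_i\tau^{-i}\tau^{m-i}=0 .
\]

\emph{Removing the twist.} The variable $\mathcal N$ has bounded second moment. By Lemma~\ref{neck} we may keep in \eqref{exact} only the loops for which $x$ and $y$ share a pocket. For each such loop apply (G) and average over the noise in the pocket. The two rings involve disjoint variables, so
\[
\lim\E\sum_O\iint_{x,y\in O}\alpha_x(O,y)\,\overline{\beta_y(O,x)}\,dx\,dy=0,
\]
with the sum restricted to loops that meet both $B(z,Ks)$ and $B(w,Kt)$.

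Suppose that $O$ does not fork in $A(z;2Ks,d)$. Then all the points $y$ lie in the branch that defines $\alpha(O)$, and all the points $x$ lie in one branch for $\beta$. Write $\beta(O,z)$ for the value of $\beta$ on a branch that meets $B(z,s)$. By \eqref{size} and Lemma~\ref{fork}(3),
\begin{equation}\label{pair}
\Big|\lim\E\sum_O\alpha(O)\,\overline{\beta(O,z)}\Big|\le C(s/d)^{2+a}.
\end{equation}
Moreover $\beta(O,z)=\beta(O)$ unless $O$ forks in $A(w;2Kt,d)$.

{\it 1.} For $s=t$ we obtain
\[
|\langle\alpha_z,\alpha_w\rangle|\le C\big(s/\min(d_0,s+|z-w|)\big)^{2+a},
\]
using \eqref{norms} for nearby pairs. The row sums of this matrix are at most $Ch^2$, and Schur's test applies.

{\it 2.} By linearity assume that $V$ is a single probe, of scale $s\le t$. Cover the support of $\phi$ by disjoint half-open dyadic squares $Q_0$, each with side $d$ comparable to $\frac1{100}\min(d_0,\operatorname{dist}(Q_0,w))$. There are $O(h^2)$ squares of side comparable to $d_0$, and $O(1)$ of each smaller side. It suffices to prove that
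\begin{equation}\label{one}
|\langle V(\phi1_{Q_0}),\beta\rangle|\le Ct\,(t/d)^{a/2}.
\end{equation}
By \eqref{pair}, replacing $\beta(O)$ by $\beta(O)-\beta(O,z)$ in the term of each $z$ costs at most $Cs(d/s)^2(s/d)^{2+a}\le Ct(t/d)^a$. After this replacement only pockets that fork in $A(w;2Kt,d)$ contribute.

For such a pocket, call a dyadic square $Q\subset Q_0$ \emph{split} if two branches for $\beta$ meet the concentric square $3Q$. Partition $Q_0$ into maximal unsplit squares of side at least $s$, and split squares of side $s$. On each of them $\beta(O,z)$ is constant over the $z$ that contribute. Each of them, other than $Q_0$, has a split parent. If $Q$ has side $u$, this forces a fork in an annulus around $Q$ with radii $Cu$ and $d$. That annulus is disjoint from the one around $w$.

Use Cauchy--Schwarz, part~1 for $V(\phi1_Q)$, and Lemma~\ref{fork}(3) in the two independent annuli. The total is at most
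\[
C\sum_{u\le d\text{ dyadic}}(d/u)^2\cdot u\cdot\big[(u/d)(t/d)\big]^{1+a/2}\le Ct\,(t/d)^{a/2}.
\]
This proves \eqref{one}. \qed

\pf{Theorem~\ref{grad}}
For a probe on $\hat D$ put $H(\alpha)=\int\E[g(x,\xi)1_{\{J=0\}}]\,dx$, under the conditioned law with disorder at $x$. On the conditioning event, $J=0$ exactly when a loop passes through $e_1$ and $e_2$. So Lemma~\ref{neck}, (G) and Lemma~\ref{fork}(3) give, for unit probes of scale $s$ in a fixed compact subset of $D$,
\begin{equation}\label{H}
\lim H(\alpha)=4\langle\alpha,\mathbf e\rangle+O(s^{2+a}).
\end{equation}
Suppose the ring has three strands. If all three are linked to marked points, then $J=I+\nu$, where $\nu$ is determined outside the inner square; put $\Theta=\tau^\nu$. Otherwise $J$ does not depend on $I$; put $\Theta=0$. By \eqref{charge},
\begin{equation}\label{Theta}
H(\alpha)=\E[\chi\,\Theta].
\end{equation}

Let $z\in r\Z^2$, and let $z'$ be the next point of $r\Z^2$ in direction $m$. Let $z_j$ be the point of $s_j\Z^2$ nearest to $z$. The rings at $(z_j,s_j)$ are nested and independent, and they surround $z$ and $z'$. Couple the two positions of the disorder using the same noise in the first ring and outside it. Primes will refer to $z'$.

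Let $\mathcal B_j$ be the event that the rings $0,\dots,j-1$ are bad. Put $\omega=(4K)^{-1-a/2}$. By Lemma~\ref{good}, $\PP(\mathcal B_j)\le\omega^j$ for a set of $n$ in the ultrafilter. If ring $j$ is quiet then $J=J'$. If it is good then $\tau^{J'}-\tau^J=(\tau^{I'}-\tau^I)\Theta$. Let $\alpha_{z,j}$ be the probe with charge
\[
\chi_{z,j}=1_{\{\text{ring }j\text{ is good}\}}\,\E\big[1_{\mathcal B_j}(\tau^{I'}-\tau^I)\mid\xi_j\big].
\]
This charge does not depend on $D$, and $|\chi_{z,j}|\le2\omega^j$ because $\mathcal B_j$ is independent of $\xi_j$. Stopping at the first ring that is not bad and using \eqref{Theta}, we get
\[
F_n(z')-F_n(z)=\sum_{j<j(r)}H(\alpha_{z,j})+O(\omega^{j(r)}).
\]
Let $j(r)$ be the least $j$ with $\omega^j\le r^{1+a/4}$. Then $s_{j(r)}\to0$.

Multiply by $r\phi(z)$, sum over $z$, and take the limit in $n$. As $r\to0$, the left side tends to $-\int F\partial_m\phi$, and the remainder is $O(r^{a/4})$. The sum of $r\chi_{z,j}$ over the $(s_j/r)^2$ points with $z_j=0$ is at most $8(4K)^{-aj/2}s_j$ in modulus. Dividing it by this number defines the charge of $\alpha^{r,m,j}$.

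The errors in \eqref{H} add up to $o(1)$. By Theorem~\ref{bessel}(1), so do the errors from replacing $\phi(z)$ by $\phi(z_j)$. \qed

\pf{Theorem~\ref{cyl}}
Measure lengths and circulations in units of $R_k$, and drop the index $k$. Write $\approx$ for equality up to an error that tends to zero in probability in the iterated limit. Fix $\Lambda$ and $\varepsilon_0>0$. By a diagonal argument it suffices to find constants that work outside an event of probability $C\varepsilon_0$. Probes are unchanged by a global sign change, so we need only treat pockets on the blue side of their loop. Fix $\eta<10^{-3}/\Lambda$.

\emph{A local form of the circulation.} By Lemma~\ref{fork}(3), with probability tending to one, no pocket forks in any annulus $A(z;2Ks_m,\eta)$ with $z\in s_m\Z^2$ at bounded height. The same is true for any noise of bounded density. On this event let $O$ have diameter more than $3\eta$. Then at most one component of $O\cap B(z,\eta)$ meets $B(z,2Ks_m)$. The value $\alpha^m_z(O)$ is determined by that component and by the noise in $B(z,2Ks_m)$.

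For an open set $\Omega$, apply the same recipe to each component of $\Omega\cap B(z,\eta)$ that has exactly one crossing component in $A(z;2Ks_m,\eta)$. Sum over components, $z$ and $m$, with coefficients $b_ms_m$, and call the result $\mathcal V(W,\Omega)$. It is a sum of terms, each depending only on $(W,\Omega)$ in a square of radius $\eta$. If $\Omega$ is a disjoint union of pockets of diameter more than $3\eta$, then $\mathcal V(W,\Omega)$ is the sum of their circulations.

\emph{Loops in a strip.} A loop that misses a vertical band of width $1/200$ lies in one of finitely many strips that embed in the plane. Copy the noise of that strip to the plane. Then \eqref{small} gives:
\begin{itemize}
\item[(P)] For any noise of bounded density, $V(O)\approx0$ simultaneously for all pockets of diameter more than $3\eta$ whose loop has diameter at least $\eta$, has bounded height, and misses such a band.
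\end{itemize}
The number of these pockets is tight by Lemma~\ref{fork}(2).

\emph{The main claim.} Take $h>2\Lambda$ so large that, except with probability $\varepsilon_0$, there are yellow clusters winding around the cylinder within the heights $[h,2h]$ and within $[-2h,-h]$. In each band take the one nearest to the middle. Let $\ell_\pm$ be their boundary loops facing the middle, and let $O_\pm$ be the pockets of $\ell_\pm$ that contain the middle. The circulations $V(O_+)$ and $V(O_-)$, set to zero if undefined, are independent.

Let $O$ be a pocket as in the statement. If a lift of its loop $\ell$ to the plane has horizontal extent at most $3/4$, then $[O]=0$ and (P) applies. Otherwise we claim that
\begin{equation}\label{claim}
V(O)+1_{\{\text{top}\in O\}}V(O_+)+1_{\{\text{bottom}\in O\}}V(O_-)\approx0 .
\end{equation}
The same proof, with $\ell$ omitted and $O$ the whole cylinder, gives $V(O_+)+V(O_-)\approx0$. By independence there is then a constant $\Gamma$ with $V(O_-)\approx\Gamma\approx-V(O_+)$, outside an event of probability $C\varepsilon_0$. So \eqref{claim} proves the theorem.

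The left side of \eqref{claim} is $\mathcal V(W,\Omega)$, where $\Omega=O\cap O_+\cap O_-$. Let $\Omega_0$ be the component of the complement of $\ell\cup\ell_+\cup\ell_-$ that contains $\Omega$. Among the eight vertical slabs of width $1/50$ centered at multiples of $1/8$, the loop $\ell$ crosses two opposite ones. Call them slab~1 and slab~2. We perform surgeries of two kinds. Their locations range over a finite set of patterns, so we can run every pattern on the same $W$ and use a union bound.

\emph{Blue barriers.} Consider the four vertical lines at distance $1/5$ from the center of slab~1 or slab~2. Cover them, between the heights $\pm3h$, by squares of radius $\varepsilon$. Around each square that lies in $\Omega_0$ at distance at least $10\varepsilon$ from the three loops, add a blue circuit within the doubled square. This changes neither the three loops nor $\mathcal V(W,\Omega)$.

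A yellow path in $\Omega_0$ of diameter at least $1/100$ can now meet these lines only within $12\varepsilon$ of one of the loops. This would give $N(y;20\varepsilon,1/400)\ge4$ at a point of a line, in the original coloring. By (A) we can fix $\varepsilon$ so that this has probability at most $\varepsilon_0$. Discard this event, and let $W^\emptyset$ be the new noise.

\emph{Yellow walls.} Surgery $i$ adds two yellow vertical crossings between the heights $\pm3h$, one in each outer third of slab $i$. For $S\subset\{1,2\}$, let $W^S$ be obtained from $W^\emptyset$ by the surgeries in $S$, each always using the same auxiliary randomness. For $S\ne\emptyset$, the walls and the yellow sides of the three loops belong to one yellow cluster $Y^S$.

Let $Y_i$ be the set of hexagons that are joined by a yellow path in $\Omega_0$ to $\partial\Omega_0$ after surgery $i$. Such a path can reach $\partial\Omega_0$ only where surgery $i$ has changed a color. Because of the barriers, $Y_i$ stays within $1/5$ of the center of slab $i$, and is not affected by the other surgery. Thus $Y^S\cap\Omega_0=\bigcup_{i\in S}Y_i$.

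Remove from $\Omega$ the $2\rho$-neighborhoods of the $Y_i$ with $i\in S$. Then remove all remaining components of diameter at most $3\eta$, and call the result $\Omega^S$. Since $Y_1$ and $Y_2$ are at distance at least $1/10$, in each square of radius $\eta$ one of the two surgeries has no effect on $(W^S,\Omega^S)$. Hence
\[
\sum_{S\subset\{1,2\}}(-1)^{|S|}\,\mathcal V(W^S,\Omega^S)=0 .
\]
For $S\ne\emptyset$, each component of $\Omega^S$ is a pocket of a boundary loop of $Y^S$. That loop is confined between $\ell_-$ and $\ell_+$ and between two consecutive walls, so it misses a vertical band of width $1/200$. By (P) these three terms are $\approx0$. So is the term $S=\emptyset$, and this is \eqref{claim}. \qed

\pf{Theorem~\ref{cr}}
By compactness of the unit sphere, it suffices to find $c$ with $\int F\,c\cdot\nabla\phi=0$ for a given finite list of pairs $(D,\phi)$. Include in the list a $\phi$ that equals $1$ on a square. Regard a field $V$ as the vector with components $V(\phi)$ in the direct sum of the corresponding Hilbert spaces. By Theorem~\ref{bessel}(1), a field of small scale has norm at most $C$ times its weight. Constants may now depend on the list.

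\emph{Choice of fields.} Choose $r_k\to0$ such that $Z^{r_k}=(Z_1^{r_k},Z_2^{r_k})$ converges weakly to some $\zeta=(\zeta_1,\zeta_2)$. By Mazur's lemma there are convex combinations $V_k$ of these pairs, of scale $o(r_k)$, that converge to $\zeta$ in norm. Fix a large dyadic $\lambda_0$ and put $R_k=\lambda_0r_k$.

Restriction to loops with diameter in a given dyadic range defines mutually orthogonal projections. So the part of $\zeta$ carried by diameters in $[R_k/\Lambda,2\Lambda R_k]$ tends to zero, and so does the corresponding part of $V_k$. The square where $\phi=1$ contains of order $(\Lambda R_k)^{-2}$ disjoint translates of $B(0,\Lambda R_k)$ by vectors of $R_k\Z^2$, and they contribute equally. Hence both components of $V_k$ satisfy \eqref{small}.

Theorem~\ref{cyl} gives a pair of constants $\Gamma_{k,n}\in\mathbb C^2$. Choose unit vectors $c_{k,n}$ with $c_{k,n}\cdot\Gamma_{k,n}=0$, and put $X_k=c_{k,n}\cdot V_k$. As a vector, $X_k=c_k\cdot V_k$ with $c_k=\lim c_{k,n}$.

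Let $\beta$ be a unit probe at $(0,t)$, where $t=R_k/\lambda$ and $\lambda$ is a fixed large dyadic number. Put $h=\log^2\lambda$ and $\mu=\lambda^{a/4}$. All bounds below are uniform in $\beta$, and $o(\cdot)$ refers to $k\to\infty$.

\emph{On the cylinder.} Let $\phi_h$ be the indicator of the heights between $\pm hR_k$ on $\mathcal C_{R_k}$. Then $\|X_k(\phi_h)\|\le Ch^2R_k$. We split $\langle X_k(\phi_h),\beta\rangle$ according to the loop.

Monochromatic circuits around the cylinder occur independently in separated bands. So the part of $\beta$ carried by loops that reach height $\pm hR_k/2$ has norm at most $Ce^{-h/C}$. By \eqref{norms}, the part carried by loops of diameter below $R_k/\Lambda$ has norm at most $C\lambda/\Lambda$.

For the other loops, the value of $X_k(\phi_h)$ at $O$ is the circulation $X_k(O)$, and $\beta(O)\ne0$ implies $\diam O\ge t$. By Theorem~\ref{cyl} these circulations are $o(R_k)$ outside an event of probability $o(1)$. Over these loops $\sum_O|\beta(O)|$ has bounded moments, so Cauchy--Schwarz bounds the contribution of the exceptional event by $o(R_k)$ as well. Letting $\Lambda\to\infty$ gives
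\begin{equation}\label{oncyl}
|\langle X_k(\phi_h),\beta\rangle|\le Ct\,\lambda h^2e^{-h/C}+o(t).
\end{equation}

\emph{Back to the polygon.} Define
\[
G=\big\langle X_k(1_{B(0,\mu t)}),\ \beta\,1_{\{\ell\subset B(0,R_k/4)\}}\big\rangle .
\]
This number involves only one flat square. So it is the same on the cylinder and, after translation by $w\in t\Z^2\cap\operatorname{supp}\phi$, on $\hat D$.

We compare $\langle X_k(\phi),\beta_w\rangle$ with $\phi(w)G$. The part of $\phi$ outside $B(w,\mu t)$ is handled by Theorem~\ref{bessel}(2). Replacing $\phi$ by $\phi(w)$ inside this square costs $O((\mu t)^2)$. Dropping the loops that leave $B(w,R_k/4)$ costs $C\mu t\lambda^{-a/2}$, by \eqref{norms}. Thus
\[
|\langle X_k(\phi),\beta_w\rangle-\phi(w)G|\le Ct\big(\mu^{-a/2}+(h^2+\mu)\lambda^{-a/2}\big)+o(t).
\]
The same bound holds on the cylinder for $\phi_h$ and $w=0$. With \eqref{oncyl}, it follows that on $\hat D$
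\[
|\langle X_k(\phi),\beta_w\rangle|\le t\,\epsilon(\lambda)+o(t),\qquad\text{where }\epsilon(\lambda)\to0\text{ as }\lambda\to\infty .
\]
Multiplying by $t\,\overline{\phi(w)}$ and summing over $w$, we see that the field generated by $\beta$ has inner product at most $C\epsilon(\lambda)+o(1)$ with $X_k$.

Apply this to the first $j_0$ terms of $Z_m^{r_k}$. The remaining terms have total weight at most $C(4K)^{-aj_0/2}$. Choosing $j_0$ and then $\lambda_0$ large makes $\limsup_k|\langle X_k,Z_m^{r_k}\rangle|$ as small as we wish, for $m=1,2$. Along a subsequence $c_k\to c$. Then $X_k\to c\cdot\zeta$ in norm, and these inner products tend to $\langle c\cdot\zeta,\zeta_m\rangle$.

So the Gram matrix of $\zeta_1,\zeta_2$ is singular, and $c\cdot\zeta=0$ for some unit vector $c$. By Theorem~\ref{grad}, $\int F\,c\cdot\nabla\phi=0$ for each pair in the list. \qed

\pf{Theorem~\ref{univ}}
Let $c$ be given by Theorem~\ref{cr}. Suppose that it is a complex multiple of a real vector, and take for $D$ a triangle $P_0P_1P_2$ with $P_0P_1$ parallel to that vector. Then $F$ is constant on each segment parallel to $P_0P_1$. By Lemma~\ref{bdry} its value there lies in $[\tau,\tau^2]\cap[\tau^2,1]$. So $F\equiv\tau^2$, which contradicts $F(P_0)=1$.

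Hence there is an invertible real linear map $L$, independent of $D$, that turns $c\cdot\nabla$ into a multiple of $\bar\partial$. By Weyl's lemma $F\circ L^{-1}$ is holomorphic. We conclude as in~\cite{beffara}. By Lemma~\ref{bdry} its boundary values wind once around each point inside the triangle $1,\tau,\tau^2$, and not around any point outside. By the argument principle it is the conformal map onto this triangle. Lemma~\ref{bdry} now gives the limit $\Pi(LQ)$ for every discretized polygonal quad.

By the Schoenflies theorem, a general quad $Q$ is the image of $[0,1]^2$, crossed horizontally, under a homeomorphism of the plane. Let $Q'$ and $Q''$ be close polygonal approximations of the images of $[-\varepsilon,1+\varepsilon]\times[\varepsilon,1-\varepsilon]$ and $[\varepsilon,1-\varepsilon]\times[-\varepsilon,1+\varepsilon]$. A blue horizontal crossing of $Q'$ gives a crossing of $Q$, and a yellow vertical crossing of $Q''$ prevents one. By Rad\'o's theorem~\cite[Theorem~2.11]{pommerenke}, uniform convergence of Jordan boundaries implies uniform convergence of the normalized Riemann maps. So both resulting bounds tend to $\Pi(LQ)$ as $\varepsilon\to0$.

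A countable family of polygons suffices for these comparisons. Therefore the limit along the ultrafilter is attained, for all quads at once, along a subsequence.

Finally, suppose that the limit is invariant under a rotation $\mathcal R$. Then $L\mathcal RL^{-1}$ preserves conformal moduli and has determinant one, so it is a rotation. Thus $\mathcal R$ commutes with $L^{\mathsf T}L$. If the angle of $\mathcal R$ is not a multiple of $\pi$, this makes $L$ a similarity, and $\Pi(LQ)=\Pi(Q)$. \qed

\pf{Theorem~\ref{gauss}}
Under our hypotheses, Muirhead and Vanneuville~\cite{mv} prove that $\{f\ge0\}$ crosses large rectangles of any fixed aspect ratio with probability bounded below; for the Bargmann--Fock field this is due to~\cite{bg}. We approximate $f$ by an admissible sequence, using truncation and a Cameron--Martin shift as in~\cite{mv}.

Choose $\kappa\in(0,1)$ with $(1-\kappa)(\beta-1)>1$. Put $\rho=R^{-\kappa}$, and let $\delta$ be dyadic and comparable to $R^{-3}$. For $y\in\delta\Z^2$, let $W_y$ be the white noise of the square of side $R\delta$ centered at $Ry$. Color $x$ by the sign of
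\[
\tilde f(x)=\sum_{|y-x|\le\rho}q(R(x-y))\,W_y .
\]
This rule is nondecreasing and odd. The centered Gaussian variable $f(Rx)-\tilde f(x)$ has variance at most $C(R\rho)^{2-2\beta}+C(R\delta)^2\le CR^{-2-4\varepsilon}$, for some $\varepsilon\in(0,1/4)$.

A fixed square contains polynomially many sites. With probability tending to one, $|\nabla f|\le R^{1/2}$ on its dilate by $R$. So with probability tending to one, in that square,
\[
\{f(R\,\cdot)>R^{-1-\varepsilon}\}\subset\text{blue set}\subset\{f(R\,\cdot)>-R^{-1-\varepsilon}\}.
\]
Shift the white noise by $\pm CR^{-1-\varepsilon}$ on a larger square, of side $O(R)$. Since $q\ge0$, this moves $f$ by at least $R^{-1-\varepsilon}$ in the region considered. By the Cameron--Martin formula it changes the law by $O(R^{-\varepsilon})$ in total variation. Hence the crossing probabilities of the blue set, of $\{f(R\,\cdot)>0\}$ and of $\{f(R\,\cdot)\ge0\}$ differ by $o(1)$, uniformly over quads in the fixed square.

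It follows that the models are admissible along any sequence $R\to\infty$, after dropping finitely many terms. Their subsequential limits are those of $f$, so they are invariant under rotation by $\pi/2$. By Theorem~\ref{univ}, every such sequence has a subsequence along which the limit is $\Pi(Q)$. \qed

\end{document}
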